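\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\F}{\mathbf F}
\newcommand{\M}{\mathbf M}
\newcommand{\Isom}{\mathrm{Iso}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\defin}[1]{\textbf{\textit{#1}}}
\def\pmp{p.m.p.\@}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{qu}[thm]{Question}
\newtheorem{claim}{Claim}
\newtheorem*{convention}{Convention}
\newenvironment{cproof}{\begin{proof}[Proof of the claim]}{\end{proof}}

\title{Bounded orbit equivalence for Markov chains\\ over free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

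\begin{abstract}
We classify finite-state Markov chains over a non-abelian free group up to
bounded orbit equivalence. Two such chains, ergodic and essentially free, are
bounded orbit equivalent if and only if they have the same $f$-invariant. Bowen
and Lin proved that this condition is necessary. We prove that it is sufficient.

It follows that every such chain with positive $f$-invariant is bounded orbit
equivalent to a Bernoulli shift. This covers Ising models that are not factors
of i.i.d.\ and chains with arbitrary finite factors. We also classify the actions
of a free group on the quotients of the isometry group of its Cayley tree by
finite index subgroups of the free group. The theorem fails for isometric orbit
equivalence, and it fails for countable state spaces.
\end{abstract}

\noindent\textbf{MSC:} 37A20, 37A35, 37A15, 60K35.\\
\textbf{Keywords:} Quantitative orbit equivalence, graphings, free groups,
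Markov chains, $f$-invariant, measurable matchings.

\tableofcontents

\section{Introduction}

This article determines when two Markov chains over a free group define the
same graphing up to bounded distortion. Let $\F$ be the free group on a basis
$\Sigma$ of cardinality $r\geq2$. A probability-measure preserving (\pmp) action
of $\F$ defines a graphing, in which every point is joined to its images under
the generators. Two essentially free actions are \defin{bounded orbit
equivalent} if some isomorphism of the probability spaces maps almost every
component of the first graphing onto a component of the second in a
$C$-biLipschitz way, for a single constant $C$. When $C=1$ they are
\defin{isometric orbit equivalent}, a notion introduced by Joseph \cite{Jos}.

For ergodic actions of $\mathbb Z$, bounded orbit equivalence is just conjugacy
up to time reversal, by a theorem of Belinskaya \cite{Bel}. For finitely
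generated amenable groups it preserves entropy \cite{Aus}, although for
$\mathbb Z^d$ with $d\geq2$ it does not preserve mixing \cite{FF}. For free
groups the role of entropy is played by Bowen's $f$-invariant \cite{Bowf}, and
Bowen and Lin proved the following.

\begin{thm}[{Bowen--Lin \cite[Thm.~1.1]{BL}}]\label{thm.BL}
Two essentially free \pmp{} actions of $\F$ that have finite generating
partitions and are bounded orbit equivalent have the same $f$-invariant.
\end{thm}

Much less was known in the other direction. Joseph constructed a mixing and a
non-mixing action of $\F$ that are isometric orbit equivalent \cite{Jos}. Bowen
showed that all ergodic, essentially free Markov chains over $\F$ are orbit
equivalent \cite{BowMC}, and Wr\'obel showed that every free ergodic action is
orbit equivalent to a totally weak mixing one \cite{Wro}. These last two results
do not bound the distortion.

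Markov chains are the natural test class for a converse to
Theorem~\ref{thm.BL}. A \defin{Markov chain} over $\F$ is given by a finite set
$A$, a fully supported probability $\pi$ on $A$, and stochastic matrices
$(P_s)_{s\in\Sigma}$ that preserve $\pi$. It is the shift-invariant measure on
$A^{\F}$ under which the states propagate independently along the edges of the
Cayley tree, following $P_s$ along the edges labelled $s$. By \cite{BowMarkov},
its $f$-invariant is
\begin{equation}\label{eq.f}
f=\sum_{s\in\Sigma}h(P_s)-(r-1)H(\pi),
\end{equation}
where $h(P_s)$ is the entropy of the stationary chain with matrix $P_s$. Up to
conjugacy, the ergodic and essentially free chains are weakly dense among all
\pmp{} actions of $\F$ \cite{BowMC}. Over $\mathbb Z$, mixing Markov chains are
classified by entropy \cite{FO}. Over $\F$, the $f$-invariant does not classify
them up to conjugacy, see Example~\ref{ex.ising} and the discussion in
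\cite{BowEx}. We show that it does classify them up to bounded orbit
equivalence, even without mixing.

\begin{thm}[see Theorem \ref{thm.main}]\label{thm.intro}
Two ergodic, essentially free Markov chains over $\F$ are bounded orbit
equivalent if and only if they have the same $f$-invariant.
\end{thm}

The $f$-invariant of a Bernoulli shift is the entropy of its base, so we obtain
the following.

\begin{cor}\label{cor.bernoulli}
An ergodic, essentially free Markov chain over $\F$ is bounded orbit equivalent
to a Bernoulli shift with finite base if and only if its $f$-invariant is
positive.
\end{cor}

In particular a Bernoulli shift can be bounded orbit equivalent to an Ising
model that is not a factor of any Bernoulli shift. Moreover, every nontrivial
Bernoulli shift with finite base is bounded orbit equivalent to an action with
any prescribed finite transitive factor. These examples are discussed in
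Section~\ref{sec.examples}.

The theorem also applies to the actions studied in \cite{Jos}. Let $\Isom(\F)$
be the isometry group of the Cayley tree. For a finite index subgroup
$\Lambda\leq\F$, equip $\Isom(\F)/\Lambda$ with its Haar probability measure.

\begin{cor}[see Example \ref{ex.lattices}]\label{cor.lattices}
The actions of $\F$ on $\Isom(\F)/\Lambda$ and $\Isom(\F)/\Lambda'$ are bounded
orbit equivalent if and only if $[\F:\Lambda]=[\F:\Lambda']$. The first one is
bounded orbit equivalent to a Bernoulli shift with finite base if and only if
$[\F:\Lambda]^{r-1}<(2r)!/(2r)^r$.
\end{cor}

Let us describe the proof of Theorem~\ref{thm.intro}. A Markov chain can be
viewed as a rule for gluing vertices along half-edges of matching types, and our
goal is to make the types irrelevant. We cut the lines of one generator into
long segments, called cells, and we fix a sparse tree of edges between the cells.
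This tree expands. A measurable matching theorem therefore allows us to move
the other half-edges along it, by a bounded distance, until the types seen by a
typical cell are almost independent.

There are two obstacles. The chain may contain arbitrarily large regions in
which some type never occurs, and a bounded displacement cannot bring that type
there. We leave these regions untouched. Independent types would also create
such regions, so we force a bounded number of half-edges in each cell to display
all the types. Both corrections are made in a way that keeps the law of each
single half-edge \emph{exactly} unchanged. The remaining dependence then lives on
finite clusters, and Ornstein's theorem converts it into i.i.d.\ labels. What is
left is a graphing that does not depend on the chain, together with one number,
the entropy of these labels.

Moving half-edges is a form of the edge sliding used in \cite{BowMC}, and
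Lemma~\ref{lem.primitive} is a variant of the first step of that paper. We also
rely on Stepin's way of applying Ornstein's theorem \cite{Ste}, on the matching
theorem of Lyons and Nazarov \cite{LN}, and on an averaging argument of Powers
\cite{Pow}.

\begin{convention}
Markov chains have finitely many states unless we say otherwise. A generator is
an element of $\Sigma$, and $a,b$ are two fixed distinct generators. The Cayley
tree has an $s$-edge from $g$ to $gs$. An $s$-line is a coset
$g\langle s\rangle$ together with its $s$-edges.
\end{convention}

\section{Preliminaries}

\subsection{Networks and Bernoulli extensions}

We need graphings that do not come from actions of $\F$. A \defin{port} is one
of the two ends of an edge. A \defin{network} is an infinite connected oriented
graph of bounded degree whose vertices, edges and ports may carry labels. Edge
labels take finitely many values.

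Our random networks are rooted and unimodular, that is, they satisfy the
mass-transport principle \cite{AL}. Almost surely they have no nontrivial
automorphism. Moving the root along the edges then defines a graphing on the
space of rooted networks, and we call the network ergodic if this graphing is
ergodic. We write $N\approx N'$ if the graphings of $N$ and $N'$ are measurably
biLipschitz. An essentially free invariant measure on $A^{\F}$ is a random
network, namely the labelled Cayley tree. For such networks, $\approx$ is
bounded orbit equivalence.

For $0\leq h<\infty$, let $N[h]$ be the network $N$ with additional i.i.d.\
vertex labels of entropy $h$. It is ergodic if $N$ is. The next lemma is a
version of Stepin's argument; see also \cite[Sec.~3]{BHI}.

\begin{lem}\label{lem.bernoulli}
Let $N$ be an ergodic random network with root $o$. Add a label at each vertex
$v$, independently given $N$, with a law $\kappa_v$ that depends measurably on
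$(N,v)$ and takes countably many values. If $h=\mathbb E H(\kappa_o)$ is finite,
then the resulting graphing is isomorphic to that of $N[h]$, by a map that does
not change $N$.
\end{lem}

\begin{proof}
Let $\mathcal R$ be the equivalence relation of $N$, on the space $(Z,\mu)$. For
a set $Y\subseteq Z$ of positive measure, let $[Y,h]$ denote the addition of
i.i.d.\ labels of entropy $h$ at the vertices that lie in $Y$. Choose an
aperiodic element of the full group of $\mathcal R|_Y$ and apply Ornstein's
theorem \cite{Orn} along its orbits. This shows that $[Y,h]$ does not depend on
the law of the labels, up to isomorphism over $N$. By ergodicity, two sets of the
same measure are related by a partial isomorphism of $\mathcal R$, which can be
used to transport labels. Thus $[Y,h]$ depends only on $\mu(Y)$ and $h$.

For countable decompositions $h=\sum h_i$ or $Y=\bigsqcup Y_i$, the extension
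$[Y,h]$ is the independent superposition of the $[Y,h_i]$ or of the $[Y_i,h]$.
If $\mu(Y)=2^{-n}$, we split each label into $2^n$ independent labels and spread
them over $Z$. This gives $[Y,h]\cong[Z,\mu(Y)h]$. The same holds for every $Y$,
by the binary expansion of $\mu(Y)$. It remains to sum over the sets on which
$\kappa_v$ is constant.
\end{proof}

In particular $N[h]$ is well defined and $N[h][h']\approx N[h+h']$. Moreover
$N\approx N'$ implies $N[h]\approx N'[h]$. The lemma also applies to data chosen
independently in disjoint finite sets of vertices or edges. Indeed, since $N$
has no automorphism, we can number the elements of each set measurably and
record the data at one vertex.

\begin{rmq}\label{rmq.FO}
Suppose that $N$ is a labelled Cayley tree. Add independent copies of a mixing
stationary Markov chain of entropy $h$ along the $s$-lines. The result is again
isomorphic to $N[h]$, by the Friedman--Ornstein theorem \cite{FO} applied along
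each line.
\end{rmq}

\subsection{Types of edges}

We always present a Markov chain by finite sets $E_s$ of \defin{types} and maps
$\inn_s,\out_s:A\to E_s$. Both maps send $\pi$ to the same fully supported
probability $\pi_s$, and
\[
P_s(\alpha,\beta)=
\begin{cases}
\pi(\beta)/\pi_s(t)&\text{if }\out_s(\alpha)=\inn_s(\beta)=t,\\
0&\text{otherwise.}
\end{cases}
\]
Each edge is labelled by its generator and its type. The two sides of an edge
are independent given its type. Every Markov chain is conjugate to one of this
form: let the new state of a vertex list the old states of the vertex and of its
neighbors, and let the type of an edge be the pair of old states at its ends.
In such a presentation, \eqref{eq.f} reads
\begin{equation}\label{eq.ftypes}
f=H(\pi)-\sum_{s\in\Sigma}H(\pi_s).
\end{equation}

\begin{lem}\label{lem.free}
An ergodic Markov chain is essentially free if and only if some $\inn_s$ is not
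injective, that is, if and only if some $P_s$ is not a permutation matrix.
\end{lem}

\begin{proof}
If every $\inn_s$ is injective, then every $P_s$ is a permutation matrix and the
measure has finite support. Otherwise some $P_s$ has a recurrent class that is
not a cycle. The sequence of states along an $s$-line in this class has a
non-atomic law, and by ergodicity almost every configuration contains such a
line. Almost surely this sequence is not periodic. It also differs from every
shift of the sequence on any other $s$-line, because the two sequences are
independent given the type of an edge separating them. Hence no nontrivial
element of $\F$ fixes the configuration.
\end{proof}

\subsection{Gluing pieces}

Let $N$ be a random network that is a tree, and let $S$ be the set of edges
whose labels belong to a prescribed set. Cut every edge outside $S$ into its two
ports. The resulting components, with their dangling ports, are the
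\defin{pieces}. The \defin{color} $\tau$ of a dangling port consists of the
label of its edge and of its direction, incoming or outgoing. The color at the
other end of the edge is denoted by $\bar\tau$.

Let $Q_\tau$ be the law of the piece of the root with a marked port of color
$\tau$ at the root, biased by the number of such ports.

\begin{df}
The network $N$ is \defin{free over} $S$ if it can be generated as follows.
Start with the piece of the root. To each dangling port, say of color $\tau$,
attach an independent piece of law $Q_{\bar\tau}$ by its marked port. Repeat this
for the new dangling ports, and so on.
\end{df}

For example, a Markov chain is free over the empty set.

\begin{lem}\label{lem.gluing}
Let $N$ be free over $S$.
\begin{enumerate}[(i)]
\item The law of $N$ is determined by the law of the piece of the root.
\item The network $N$ is free over every larger set of edges defined by labels.
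\item Transform the pieces independently, by a possibly random rule that makes no
reference to a root. The rule may change labels within the piece and may
reattach dangling ports to other vertices of the piece, but it keeps their
colors. Then the resulting network is free over $S$.
\item Suppose that each piece assigns to each of its dangling ports a symbol from
a finite set. Add to the label of each edge outside $S$ the symbols at its two
ends. Then the resulting network is free over $S$. Given the old piece, the
symbols coming from the far ends of its ports are independent. At a port of color
$\tau$, the far symbol is distributed as the symbol of the marked port under
$Q_{\bar\tau}$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (i) follows from the definition. For (ii), note that the bias in $Q_\tau$
depends only on the ports at the root. The biased law of a large piece is thus
obtained by growing a small piece of law $Q_\tau$ along the additional edges.
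For (iii), the mass-transport principle inside a piece shows that marking a port
of color $\tau$ before or after applying the rule gives the same law. The rule
therefore commutes with the recursive construction. For (iv), reveal the far
symbol of a port before the far piece. The law of the far piece given this symbol
is the biased law associated with the refined color.
\end{proof}

If the rule in (iii) can be undone and moves ports by a bounded distance, then
the new network is equivalent to $N$ for $\approx$.

\begin{rmq}\label{rmq.lines}
Consider a labelled Cayley tree that is free over the $u$-edges, for some
generator $u$. Assume that the labels along a $u$-line, including the colors of
the dangling ports, form a stationary finite-state multi-step Markov chain. Then
the network is a Markov chain over $\F$. Indeed, take as states the windows of a
sufficient length along the line, and as types of $u$-edges the overlaps of
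consecutive windows. Keep the labels of the other edges as their types. The chain
so defined has the same pieces, and Lemma~\ref{lem.gluing}(i) applies.
\end{rmq}

\subsection{Measurable matchings}

We use the following case of a theorem of Lyons and Nazarov
\cite[Rem.~2.6]{LN}. A detailed proof is given in \cite[Sec.~3]{GMP}.

\begin{thm}[Lyons--Nazarov]\label{thm.LN}
Consider a bipartite graphing of bounded degree with parts $V$ and $V'$ such that
$\mu(V)=\mu(V')<\infty$. Assume that every measurable subset $Y$ of either part
has a set of neighbors of measure at least $\min\{2\mu(Y),\frac23\mu(V)\}$. Then
there is a measurable matching that covers almost every vertex.
\end{thm}

\section{Reduction to a mixing generator}

The main construction needs a small supply of independent labels, and it needs
the matrix $P_a$ to be \defin{primitive}, that is, irreducible and aperiodic. We
first obtain the labels by sorting some pairs of ports.

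\begin{lem}\label{lem.seed}
Let $X$ be an ergodic, essentially free Markov chain. There are an ergodic,
essentially free Markov chain $X'$ and $\varepsilon>0$ such that
$X\approx X'[\varepsilon]$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem.free}, there are a generator $s$ and two states
$\beta_0\neq\beta_1$ with $\inn_s(\beta_0)=\inn_s(\beta_1)$. Choose a state
$\alpha$ such that $\out_s(\alpha)$ is this type, and choose a generator
$u\neq s$. Label each $s$-edge by the state of its head. By
Lemma~\ref{lem.gluing}, the network is free over the $u$-edges. Along a $u$-line
we read a stationary Markov chain $Z$, where $Z_i$ is the pair formed by the state
of the $i$th vertex and the label of its outgoing $s$-edge.

Take a shortest cycle of $P_u$ through $\alpha$. We define two words $w,w'$ in
the alphabet of $Z$. Their first coordinates go five times around this cycle,
starting and ending at $\alpha$. At the six visits to $\alpha$, their second
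coordinates are $\beta_0$ or $\beta_1$ according to the binary words
\[001011\ \text{ for }w,\qquad 001101\ \text{ for }w'.\]
Elsewhere they have the same second coordinates, chosen so that the words have
positive probability. No proper suffix of either binary word is a prefix of
either of them. Hence two distinct occurrences of words from $\{w,w'\}$ never
overlap.

At each occurrence of $w'$, exchange the outgoing $s$-ports of the fourth and
fifth visits to $\alpha$. This turns $w'$ into $w$ and does not change the set of
places where a word from $\{w,w'\}$ occurs. Let $X'$ be the resulting labelled
Cayley tree and $Z'$ its process along a $u$-line.

The process $Z'$ is a multi-step Markov chain. Indeed, given a long enough
window of $Z'$, we can choose a position $c$ near its middle such that no
occurrence contains both $c$ and $c+1$. The event that the window takes its given
value is then the intersection of an event for $(Z_i)_{i\leq c}$ and an event for
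$(Z_i)_{i\geq c}$, and it determines $Z_c$. On this event the two halves of $Z'$
are functions of the two halves of $Z$, so they are independent. By
Lemma~\ref{lem.gluing}(iii) and Remark~\ref{rmq.lines}, $X'$ is a Markov chain.

The chain $X'$ is ergodic, because its invariant events lift to $X$. A line that
visits $\alpha$ almost surely contains both $w$ and arbitrarily long stretches
without $w$. It is thus not periodic, and $X'$ is essentially free by
Lemma~\ref{lem.free}.

Finally, $w$ and $w'$ have the same probability, the same first letter and the
same last letter. So $Z$ is recovered in law from $Z'$ by replacing each $w$ by
$w'$ independently with probability $1/2$. By Lemma~\ref{lem.gluing}(i) and (iii),
performing the corresponding exchanges in $X'$ gives $X$. Lemma~\ref{lem.bernoulli}
concludes the proof, with $\varepsilon$ equal to $\log2$ times the frequency of
$w$ in $Z'$.
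\end{proof}

\begin{lem}\label{lem.primitive}
In Lemma~\ref{lem.seed}, one can choose $X'$ so that its matrix $P_a$ is
primitive.
\end{lem}

\begin{proof}
Let $u$ be a generator. Call $(t,t')\in E_u^2$ a $u$-transition if, with positive
probability, a vertex has an incoming $u$-edge of type $t$ and an outgoing one of
type $t'$. Consider the functions $\theta$ from $E_u$ to the unit circle such
that, for some constant $\zeta$,
\begin{equation}\label{eq.theta}
\theta(t')=\zeta\,\theta(t)\quad\text{for every $u$-transition }(t,t').
\end{equation}
The matrix $P_u$ is primitive if and only if all these functions are constant.
It is irreducible if and only if those with $\zeta=1$ are constant.

For $s\neq u$, we \emph{slide $u$ along $s$} as follows. Tile each $s$-line by a
stationary renewal process with tiles of one or two vertices. In each tile with
two vertices, exchange the two outgoing $u$-ports. The tiling is a mixing Markov
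chain, and its entropy $\eta$ is as small as we wish if the long tiles are rare.
By Remarks~\ref{rmq.FO} and \ref{rmq.lines}, sliding turns a Markov chain $Y$
into a Markov chain equivalent to $Y[\eta]$. The sets of types $E_v$ with
$v\neq s$ do not change. The old $u$-transitions remain, because of the short
tiles. Moreover, if $\alpha,\alpha'$ can be the states at the two ends of an
$s$-edge, in either order, then $(\inn_u(\alpha),\out_u(\alpha'))$ becomes a
$u$-transition.

Start with the chain given by Lemma~\ref{lem.seed}, and slide $b$ along each of
the other generators in turn. Let $\theta$ satisfy \eqref{eq.theta} for the
resulting chain, with $u=b$ and $\zeta=1$. Let $\alpha,\alpha'$ be original
states that can be joined by an $s$-edge with $s\neq b$. With positive
probability, both ends of this edge lie in short tiles in all slides that precede
the one along $s$. It follows that
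\[\theta(\inn_b(\alpha))=\theta(\out_b(\alpha'))=\theta(\inn_b(\alpha')).\]
The function $\theta\circ\inn_b$ is clearly constant along $b$-edges as well. By
ergodicity it is constant, so the new matrix $P_b$ is irreducible.

Now slide $a$ along $b$, and let $\theta$ satisfy \eqref{eq.theta} with $u=a$. If
two states $\alpha,\alpha'$ of the previous chain can be joined by a $b$-edge,
then
\[\zeta\,\theta(\inn_a(\alpha))=\theta(\out_a(\alpha'))
=\zeta\,\theta(\inn_a(\alpha')).\]
Since $P_b$ is irreducible, $\theta$ is constant. Thus the final matrix $P_a$ is
primitive. We choose the entropies of the tilings so that their sum is smaller
than the number $\varepsilon$ of Lemma~\ref{lem.seed}.
\end{proof}

\section{A canonical model}

Let $k$ be a large multiple of $3$ and put $L=k^{10}$. Cut the $a$-lines of the
Cayley tree into \defin{cells}, using independent stationary renewal processes
in which a cell has $L$ or $L+1$ vertices with equal probabilities. Number the
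vertices of each cell starting from $0$. The ports of a cell are the ends, at
its vertices, of the edges that leave it. The following ports are
\defin{special}:
\begin{itemize}
\item[--] the two $a$-ports, at the first and at the last vertex;
\item[--] the outgoing $b$-ports at the positions congruent to $k/3$ modulo $k$;
\item[--] the incoming $b$-ports at the positions congruent to $2k/3$ modulo $k$.
\end{itemize}
The other ports are \defin{movable}. According to their generator and direction,
the movable ports of a cell form $2(r-1)$ \defin{families}, each of size between
$L/2$ and $L+1$.

\begin{df}
The random network $\M_k$ is obtained from the Cayley tree with its cells by
reattaching every movable port to the first vertex of its cell. The former
positions of these ports are forgotten.
\end{df}

Almost surely, the sequence of cell lengths along an $a$-line is not periodic and
is not a shift of the sequence along another line. So $\M_k$ has no nontrivial
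automorphism, and the same holds for all the networks with cells that appear
below. The network $\M_k$ is ergodic by Remark~\ref{rmq.FO}. This section is
devoted to the following result.

\begin{thm}\label{thm.model}
Let $X$ be an ergodic, essentially free Markov chain whose matrix $P_a$ is
primitive, and let $\varepsilon>0$. For every sufficiently large multiple $k$ of
$3$, there is $h\in[0,\infty)$ such that $X[\varepsilon]\approx\M_k[h]$.
\end{thm}

We fix $X$. The symbols $c,c'$ denote positive constants that depend only on $X$,
and asymptotic notation refers to $k\to\infty$.

\subsection{Usable cells}

Call a word in $A$ admissible if it has positive probability for the chain $P_a$.

\begin{lem}\label{lem.block}
There are an integer $n_0$ and a probability measure $\sigma$ on the admissible
words of length $n_0$ with the following properties.
\begin{enumerate}[(i)]
\item Each letter has law $\pi$.
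\item The first letter and the last letter are independent.
\item Almost surely, the word contains every state.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the stationary chain $(\xi_i)_{-n\leq i\leq n}$ with $n$ large. Given
$\xi_0$, its two halves are independent. Any other coupling of the two halves
given $\xi_0$ is also supported on admissible words and satisfies (i).

Given $\xi_0$, each half contains every state with probability at least $1/2$. We
can thus couple the halves so that one of them always does. This gives a measure
satisfying (i) and (iii).

Next, let $\Delta$ be $\pi\otimes\pi$ minus the law of $(\xi_{-n},\xi_n)$. This
signed measure has zero marginals and tends to $0$. Fix a state $\alpha$. The law
of $(\xi_{-n},\xi_n)$ given $\xi_0=\alpha$ tends to $\pi\otimes\pi$. For large $n$,
adding $\Delta/\pi(\alpha)$ to it therefore gives a probability measure with the
same marginals. Use this measure for the endpoints when $\xi_0=\alpha$, and fill in
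the two halves by Markov bridges. This gives a measure satisfying (i) and (ii).

Finally, concatenate the two measures along a common letter, independently given
that letter.
\end{proof}

Add the cells to $X$, independently of the states. The special ports of a cell
sit at distinct vertices, which delimit $2L/k+1$ gaps. In the interior of each gap
fix $\lfloor k/(4n_0)\rfloor$ disjoint blocks of $n_0$ consecutive vertices. Let
$\nu$ be the law of $n_0$ consecutive states along an $a$-line, and fix $\delta>0$
with $\delta\sigma\leq\nu/2$. Given the states, mark the blocks independently,
a block carrying the word $w$ being marked with probability
$\delta\sigma(w)/\nu(w)$. A cell is \defin{usable} if each of its gaps contains a
marked block. We record which cells are usable and discard the marks.

Both $\sigma$ and $(\nu-\delta\sigma)/(1-\delta)$ give the law $\pi$ to each
letter. By the Markov property, the marks in a cell are therefore i.i.d.\ with
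parameter $\delta$. Given the marks, the states form a Markov concatenation in
which each block has one of these two laws. In particular, each state has law
$\pi$, and the parts of the cell on either side of a marked block are
independent. Hence a cell is unusable with probability at most $e^{-ck}$, and:
\begin{enumerate}[(U1)]
\item Given that a cell is usable, or given that it is not, the type of each of
its $s$-ports has law $\pi_s$.
\item Given that a cell is usable, the types of its special ports are
independent.
\item In a usable cell, each family contains a port of every type.
\end{enumerate}

The cells, joined by the edges that leave them, form a tree. Suppose that each
cell $C$ is given a law $\nu_C$ for a labelling that assigns types to its ports,
and that each $s$-port has law $\pi_s$ under $\nu_C$. The \defin{tree field} with
these laws is the random labelling in which each cell $C$ has law $\nu_C$, the
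two ports of each edge have the same type, and the two sides of an edge are
independent given this type.

In a tree field, the cells are independent given the types. Let $g_C$ be the
density of the port types under $\nu_C$ with respect to the product of the
$\pi_s$. For a finite connected set of cells, the types of the edges that meet it
have density
\begin{equation}\label{eq.density}
\prod_C g_C
\end{equation}
with respect to the product of the $\pi_s$. Each $g_C$ has integral $1$ when the
type of any single port is fixed.

We call \defin{base} the Cayley tree with its cells and with the record of which
cells are usable. Given the cells, $X$ is a tree field. By (U1) and
\eqref{eq.density}, the cells are usable independently of one another. Given the
base, the states form the tree field whose laws are those of a usable or of an
unusable cell. In particular the base is a factor of a Bernoulli shift.

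\subsection{The core}

A \defin{backbone edge} is a $b$-edge whose two ports are special. The far ends of
the $b$-edges leaving a cell lie on distinct $a$-lines. So each of the $2L/k$
special $b$-ports of a cell belongs to a backbone edge independently, with
probability $p=(L/k)/(L+1/2)$. The expected number of backbone edges at a cell is
\[D=2pL/k=(1+o(1))\,2L/k^2.\]

\begin{df}
The \defin{core} is the largest set of usable cells in which every cell has at
most $1.1D$ backbone edges, at least $0.9D$ of which lead to cells of the set.
\end{df}

Fix an integer $m$, independent of $k$, with $m\pi_s(t)\geq1$ for all $s$ and $t$.
In each family of each core cell, choose independently a uniform random set of
$m$ ports, called \defin{skeleton} ports. A port is \defin{tied} if it is a
skeleton port or if its cell is outside the core. Link two edges if they have
tied ports in the same cell. The components of this relation, on the set of edges
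between cells, are the \defin{clusters}.

\begin{lem}\label{lem.clusters}
If $k$ is large, then the core is nonempty and all clusters are finite almost
surely.
\end{lem}

\begin{proof}
Consider a cell in which at most two edges are declared excluded. Every such cell
is $0$-strong. It is $(n+1)$-strong if it is usable, has at most $1.1D-2$
non-excluded backbone edges, and at least $0.9D$ of them lead to cells that are
$n$-strong when that edge is excluded. These conditions get stronger as $n$
grows. Call the cell strong if it is $n$-strong for every $n$. A strong cell is
the root of a tree of usable cells, each with at most $1.1D$ backbone edges and
at least $0.9D$ children. Hence it belongs to the core.

Let $q_n$ be the largest probability of not being $n$-strong, over the two
lengths and the choices of excluded edges. The subtrees behind distinct $b$-ports
are independent. If $q_n\leq0.01$, the Chernoff bound thus gives
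$q_{n+1}\leq q$, where $q=e^{-ck}+e^{-c'D}$. Since $q_0=0$, a cell fails to be
strong with probability at most $q$.

For convenience, choose skeleton ports in all cells. An infinite cluster contains
an infinite non-backtracking path of cells that enters and leaves each cell by
tied ports. A path of $n$ cells starting from a given edge is specified by its
exit ports, so there are at most $(2r(L+1))^n$ such paths. Fix one, and condition
on the subdivision into cells of the $a$-lines that it meets. In each cell of the
path, exclude the two edges of the path. If both corresponding ports are tied,
then the cell is not strong or both ports are skeleton ports. This event has
probability at most $q+(2m/L)^2$. These events are independent along the path,
since they involve distinct cells and disjoint subtrees. Finally,
\[2r(L+1)\bigl(q+4m^2/L^2\bigr)<1\]
for large $k$. So the expected number of such paths tends to $0$ with $n$.
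\end{proof}

We next show that the core expands. Realize the base as a factor of any Bernoulli
shift $(\Omega,\mu)$ of $\F$. Let $B$ be a measurable set of core cells, that is,
a measurable subset of $\Omega$ that is a union of core cells. Let $\lambda(B)$ be
the measure of the set of their first vertices, so that
\[L\lambda(B)\leq\mu(B)\leq(L+1)\lambda(B).\]
Let $B^{+j}$ be the set of cells reached from $B$ by at most $j$ backbone edges
within the core.

\begin{lem}\label{lem.expansion}
If $k$ is large and $\mu(B)\leq0.6$, then $\lambda(B^{+1})\geq1.1\,\lambda(B)$.
\end{lem}

\begin{proof}
Let $U$ be the Koopman representation, so that $U_\gamma\psi$ is the value of
$\psi$ after moving the root to $\gamma$. Let $\varphi$ and $\psi$ be the
indicator functions of the vertices of $B$ that carry a special outgoing,
respectively incoming, $b$-port. Then
\[\|\varphi\|_2^2=\|\psi\|_2^2=\int\varphi=\int\psi=(L/k)\lambda(B)\leq\mu(B)/k.\]
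The backbone edges inside $B$ have measure $e=\langle\varphi,U_b\psi\rangle$.

Put $n=k^4$ and $W=\frac1n\sum_{j=0}^{n-1}U_{a^{kj}}$. Shifting the support of
$\varphi$ by $a^{kj}$ changes at most $2j$ vertices per cell of $B$. Therefore
\[\|\varphi-W\varphi\|_2^2\leq2n\lambda(B)=2k^{-5}\|\varphi\|_2^2,\]
and the same holds for $\psi$.

On the functions of mean zero, $U$ is a multiple of the left regular
representation. In $\ell^2(\F)$, let $\Pi_\pm$ be the projection onto the reduced
words that begin with $b^{\pm1}$. Then $U_b=\Pi_+U_b+U_b\Pi_-$. The partial
isometries $\Pi_+U_{a^{kj}}$, $0\leq j<n$, have orthogonal initial spaces, so
$\|\Pi_+W\|\leq n^{-1/2}$. The same bound holds for $\Pi_-$. Hence $W^*U_bW$ has
norm at most $2k^{-2}$ on the functions of mean zero. Combining these estimates,
\[
e\leq\langle W\varphi,U_bW\psi\rangle+O(k^{-5/2})\frac{\mu(B)}k
\leq\frac{\mu(B)^2}{k^2}+O(k^{-2})\frac{\mu(B)}k
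\leq(0.6+o(1))\frac{\mu(B)}{k^2}.
\]
Thus $2e\leq0.7D\lambda(B)$ for large $k$. Each cell of $B$ has at least $0.9D$
backbone edges within the core, so the edges from $B$ to the rest of the core
have measure at least $0.2D\lambda(B)$. Since a core cell has at most $1.1D$
backbone edges, $\lambda(B^{+1}\setminus B)\geq\frac{0.2}{1.1}\lambda(B)$.
\end{proof}

\subsection{Moving the ports}

For each $s\neq a$, choose an exchangeable law $\rho_s$ on $E_s^m$ such that each
coordinate has law $\pi_s$ and every type occurs almost surely. To construct it,
divide a circle of length $1$ into half-open arcs of lengths $\pi_s(t)$, drop $m$
equally spaced points with a uniform rotation, and list in random order the arcs
in which they fall.

For each family of each core cell, say of generator $s$ and size $n$, draw
independently $m$ skeleton types with law $\rho_s$ and $n-m$ ordinary types that
are i.i.d.\ with law $\pi_s$. Record only the number of skeleton draws and of
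ordinary draws of each type. These numbers define a list of $n$ \defin{slots}. A
slot is specified by its type, by whether it is a skeleton or an ordinary slot,
and by its rank among the slots of the family that share these two attributes.

Let $N_1$ be the network $X$ together with the base and the slots. We also write
on each $b$-edge whether each of its two ports is special. The added data have
entropy $O(\log L)$ per cell. By Remark~\ref{rmq.FO} and Lemma~\ref{lem.bernoulli},
\begin{equation}\label{eq.N1}
N_1\approx X[h_1],\qquad h_1=O\Bigl(\frac{\log L}{L}\Bigr).
\end{equation}

Let $S$ consist of the $a$-edges and the backbone edges. The network $N_1$ is free
over $S$. Indeed, $X$ is free over the $a$-edges, and we add the base by
Lemma~\ref{lem.gluing}(iii) and the labels of the $b$-edges by (iv). We then
enlarge the pieces by (ii). The core is determined by the large pieces, so we can
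add the slots by (iii). From now on, pieces are taken with respect to $S$.

The color of a movable $b$-port includes a \defin{far bit}, which says whether the
other port of the edge is special. By Lemma~\ref{lem.gluing}(iv), the far bits in
a piece are i.i.d.\ with parameter $p$, and independent of all its other data.

\begin{lem}\label{lem.matching}
Let $k$ be large. In each piece there is a bijection from the movable ports of
core cells to the slots that preserves generator, direction and type. It moves
ports by a distance bounded uniformly over all pieces. It can be chosen as a
measurable function of the piece that uses neither a root nor the far bits.
\end{lem}

\begin{proof}
We work on the space of rooted pieces without far bits. We first check that
Lemma~\ref{lem.expansion} applies to it. An edge of $S$ between two cells is
special at both ends. By (U2) and \eqref{eq.density}, given the base, the types of
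these edges in a piece split into independent groups that are linked only through
unusable cells. The groups are finite by Lemma~\ref{lem.clusters}. Given these
types, the states and the slots are independent from cell to cell. Thus all the
pieces can be sampled, each with its correct law, by an equivariant rule from the
base and from i.i.d.\ labels on $\F$. (This sample is only an auxiliary one, in
which types need not agree across the edges outside $S$.) Measurable sets of
cells in the space of pieces therefore lift to a Bernoulli shift, and
Lemma~\ref{lem.expansion} holds for them.

Fix a generator $s\neq a$, a direction and a type $t$. Let $V$ be the space of the
corresponding movable ports of core cells and $V'$ the space of the corresponding
slots. Both are measured by the expected number of elements per vertex. Given the
base, a family of size $n$ has on average $n\pi_s(t)$ ports of type $t$, by (U1),
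and it has on average as many slots of type $t$. Hence $\mu(V)=\mu(V')$. By (U3)
and the choice of $\rho_s$, each core cell contains between $1$ and $L+1$ elements
of $V$, and likewise for $V'$.

Choose $R$ with $1.1^R\geq3(L+1)$. Join a port and a slot if their cells are at
backbone distance at most $2R$ within the core. Let $Y$ be a measurable subset of
$V$ or of $V'$, and let $B$ be the set of cells that meet it. If
$\mu(B^{+R})\leq0.6$, then Lemma~\ref{lem.expansion} shows that the neighbors of
$Y$ have measure at least
\[\lambda(B^{+R})\geq3(L+1)\lambda(B)\geq3\mu(Y).\]
Otherwise, let $B_0$ be the complement of $B^{+2R}$ in the core. Then $B_0^{+R}$
is disjoint from $B^{+R}$, so $\mu(B_0^{+R})\leq0.4$. The elements of the other
part that are not neighbors of $Y$ lie in $B_0$, and their measure is at most
\[(L+1)\lambda(B_0)\leq\tfrac13\lambda(B_0^{+R})\leq\tfrac13\mu(V).\]
Theorem~\ref{thm.LN} now gives the bijection from $V$ to $V'$.
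\end{proof}

We modify $N_1$ as follows. Each movable port of a core cell is reattached to the
first vertex of the cell containing its slot, and it is labelled by that slot.
Each movable port of a cell outside the core is reattached to the first vertex of
its own cell, and it is labelled by its former position. Let $N_1'$ be the
resulting network. All states and lists of slots are kept, so the modification
can be undone. It moves ports by a bounded distance. Therefore $N_1'$ is free over
$S$ and
\begin{equation}\label{eq.N1prime}
N_1'\approx N_1.
\end{equation}

\subsection{Erasing the types}

\begin{proof}[Proof of Theorem \ref{thm.model}]
Let $N_2$ be obtained from $N_1'$ by erasing the states, the types of the edges
inside cells, the ranks of the slots and the former positions of the ports. It
retains the cells, the record of usable cells, the labels of the edges between
cells, and which ports are skeleton ports. This network is ergodic, and it is free
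over $S$ by Lemma~\ref{lem.gluing}(iii).

\begin{claim}
There is $h_2<\infty$ such that $N_1'\approx N_2[h_2]$.
\end{claim}

\begin{cproof}
Consider the piece of the root in $N_1'$. Condition on its cells, on which of them
are usable, on its backbone edges and on the types of its special ports. The
sequences of states in the cells are then independent, since they come from a tree
field. The lists of slots are independent of them and of one another. The far bits
are still i.i.d.\ and independent of all these data, because the bijections of
Lemma~\ref{lem.matching} ignore them. So the cells of the piece, with all their
labels and ports, are conditionally independent.

The passage to $N_2$ is made cell by cell and keeps the data on which we have
conditioned. Hence the piece of $N_1'$ is recovered in law from that of $N_2$ by
restoring the erased labels at random, independently in each cell. Only finitely
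many conditional laws occur, each with finite support. Apply this rule to all the
pieces of $N_2$. By Lemma~\ref{lem.gluing}(i) and (iii), we obtain $N_1'$ in law.
We conclude by Lemma~\ref{lem.bernoulli}.
\end{cproof}

\begin{claim}
There is $h_3<\infty$ such that $N_2\approx\M_k[h_3]$.
\end{claim}

\begin{cproof}
We give a second construction of $N_2$. Start from the base and choose uniform
skeleton ports in the core cells, as in Lemma~\ref{lem.clusters}. Then choose the
types of the edges between cells according to the tree field with the following
laws.
\begin{itemize}
\item[--] In a core cell, the skeleton ports of a family of generator $s$ have
joint law $\rho_s$, and every other $s$-port has law $\pi_s$. All these choices
are independent.
\item[--] In a cell outside the core, take the law of the port types in $X$, given
whether the cell is usable. Then permute the types uniformly within each family.
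\end{itemize}
By (U1), each $s$-port has law $\pi_s$, so the tree field is well defined. Label
the $b$-edges as before, and call the resulting network $\widetilde N$.

Before the types are added, this network is free over $S$, for the same reasons
as $N_1$. It remains free afterwards. Indeed, the law of the type of a port does
not depend on the base or on the skeleton ports. So biasing a piece by its ports
of type $t$ amounts to conditioning the marked port to have type $t$, and this is
how the tree field extends across an edge of type $t$.

Reattach the movable ports of $\widetilde N$ to the first vertices of their cells
and forget their positions. The piece of the root now has the same law as in
$N_2$. In a core cell of $N_2$ the special ports have independent types by (U2),
and the movable ports have the independent types of the slots. Outside the core,
the two laws differ only by the positions that we have forgotten. The far bits are
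i.i.d.\ and independent of the rest in both cases. By Lemma~\ref{lem.gluing}, we
have constructed $N_2$.

Let $N_3$ be obtained from $N_2$ by erasing the types. The laws used in
$\widetilde N$ are invariant under the permutations of a family that preserve its
skeleton ports. They therefore make sense on $N_3$, and given $N_3$ the types form
the tree field with these laws. For each cell $C$, the density $g_C$ depends only
on the types of the tied ports of $C$. These ports all belong to one cluster, and
the clusters are finite by Lemma~\ref{lem.clusters}. By \eqref{eq.density}, the
types in distinct clusters are thus independent given $N_3$. Only countably many
conditional laws occur, and their entropy is at most $r\log|A|$ per vertex. By
Lemma~\ref{lem.bernoulli}, $N_2\approx N_3[h]$ for some finite $h$.

Finally, $N_3$ is obtained from $\M_k$ by declaring cells usable independently,
and then choosing skeleton ports independently in the core cells. Two more
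applications of Lemma~\ref{lem.bernoulli} prove the claim.
\end{cproof}

For large $k$ we have $h_1\leq\varepsilon$. By \eqref{eq.N1}, \eqref{eq.N1prime} and
the two claims,
\[
X[\varepsilon]\approx N_1'[\varepsilon-h_1]\approx N_2[\varepsilon-h_1+h_2]
\approx\M_k[\varepsilon-h_1+h_2+h_3].\qedhere
\]
\end{proof}

\section{Classification of Markov chains}

\subsection{The main theorem}

\begin{thm}\label{thm.main}
Let $X$ and $Y$ be ergodic, essentially free Markov chains over $\F$. Then $X$ and
$Y$ are bounded orbit equivalent if and only if $f(X)=f(Y)$.
\end{thm}

\begin{proof}
The condition is necessary by Theorem~\ref{thm.BL}. Assume that $f(X)=f(Y)$. By
Lemma~\ref{lem.primitive} and Theorem~\ref{thm.model}, there are a common $k$ and
finite numbers $h,h'$ such that
\[X\approx\M_k[h]\qquad\text{and}\qquad Y\approx\M_k[h'].\]
We may assume that $h\leq h'$. Then $X[h'-h]\approx Y$. The network $X[h'-h]$ is
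the product of $X$ with a Bernoulli shift, whose base can be taken finite. It is a
Markov chain, and its $f$-invariant is $f(X)+h'-h$ by \eqref{eq.f}.
Theorem~\ref{thm.BL} gives $f(X)+h'-h=f(Y)$. Hence $h=h'$ and $X\approx Y$.
\end{proof}

Corollary~\ref{cor.bernoulli} follows, since the $f$-invariants of the nontrivial
Bernoulli shifts with finite base are exactly the positive real numbers.

\subsection{Concrete examples}\label{sec.examples}

\begin{ex}\label{ex.finite}
Let $\F$ act transitively on a finite set $Q$ with its uniform measure. The
product of $Q$ with a Bernoulli shift of entropy $t>0$ is an ergodic, essentially
free Markov chain, with $f=t-(r-1)\log|Q|$. Thus the Bernoulli shift of any finite
entropy $h>0$ is bounded orbit equivalent to the product of $Q$ with the Bernoulli
shift of entropy $h+(r-1)\log|Q|$.
\end{ex}

\begin{ex}\label{ex.ising}
In the $q$-state Potts model, the state changes across each edge with probability
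$\eta\in(0,1-1/q]$, to a uniformly chosen other state. This chain is mixing, and
\[f=r\bigl(H(\eta,1-\eta)+\eta\log(q-1)\bigr)-(r-1)\log q.\]
As $q$ and $\eta$ vary, $f$ takes every real value. So every ergodic, essentially
free Markov chain is bounded orbit equivalent to a Potts model, and in particular
to a mixing action.

The case $q=2$ is the Ising model, in which spins at distance $n$ have correlation
$(1-2\eta)^n$. Take $r=2$ and $\eta=0.15$. Then $f>0.15$, so this model is bounded
orbit equivalent to a Bernoulli shift. On the other hand, the average over the
sphere of radius $n$ has norm at least $0.7^n$ on its functions of mean zero. For a
Bernoulli shift this norm is $O(n3^{-n/2})$, by Haagerup's inequality \cite{Haa}.
Since $0.7>3^{-1/2}$, the model is not a factor of a Bernoulli shift, as is well
known \cite{Lyo}. Averages over spheres depend only on the graphing, so the model
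is not isometric orbit equivalent to a Bernoulli shift of $\F$ either. Thus
``bounded'' cannot be replaced by ``isometric'' in Theorem~\ref{thm.main}.
\end{ex}

\begin{ex}\label{ex.lattices}
Let $\Lambda\leq\F$ have index $n$. By \cite[Sec.~5.1]{Jos}, the space
$\Isom(\F)/\Lambda$ can be identified with the space of pairs $(\phi,x)$, where
$\phi$ is a Haar random isometry fixing the identity and $x\in\F/\Lambda$ is
uniform. As the state at $g\in\F$, take the permutation
$u\mapsto\phi(g)^{-1}\phi(gu)$ of $\Sigma\cup\Sigma^{-1}$ together with the coset
$\phi(g)^{-1}x$. As the type of the edge from $g$ to $gs$, take the letter
$\phi(g)^{-1}\phi(gs)$ together with the same coset. This type can be read from
the state at either end. The Haar measure is obtained by choosing the permutations
one after another, uniformly among those compatible with the previous choices. So
the action is a Markov chain, with uniform laws on $(2r)!\,n$ states and on $2rn$
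types for each generator.

By \cite[Sec.~5]{Jos}, this action is orbit equivalent to the product of the mixing
action on $\Isom(\F)/\F$ with the transitive action on $\F/\Lambda$, so it is
ergodic. It is essentially free by Lemma~\ref{lem.free}. Formula~\eqref{eq.ftypes}
gives
\[f=\log\frac{(2r)!}{(2r)^r}-(r-1)\log n,\]
which proves Corollary~\ref{cor.lattices}.
\end{ex}

\begin{rmq}
Theorem~\ref{thm.main} fails for countable state spaces, even when $H(\pi)$ is
finite. Take $\pi(n)=2^{-n}$ for $n\geq1$. Let every $P_s$ be the birth-and-death
matrix that goes from $n$ to $n+1$ with probability $1/(8n)$, goes from $n+1$ to
$n$ with probability $1/(4n)$, and otherwise stays put. This chain is ergodic and
essentially free, and its $f$-invariant is finite by \eqref{eq.f}. Let $B_n$ be the
event that the state at the root exceeds $n$. Then $\mu(B_n)\to0$ and
$\mu(sB_n\triangle B_n)=o(\mu(B_n))$ for every generator $s$. The existence of such
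sets is invariant under bounded orbit equivalence. The chains of
Example~\ref{ex.finite} have no such sets, because they have spectral gap, and yet
they realize every real value of $f$.
\end{rmq}

\begin{qu}
Does Theorem~\ref{thm.main} extend to Markov chains over virtually free groups?
In particular, is a Bernoulli shift of $\F$ bounded orbit equivalent to the
Bernoulli shift with the same finite base over the free product of $2r$ groups of
order two?
\end{qu}

\end{document}
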